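# Weak spatial mixing implies optimal mixing of Glauber dynamics in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1994 Martinelli and Olivieri proved that, for monotone spin systems on $\mathbb Z^d$, weak spatial mixing is equivalent to exponential ergodicity of Glauber dynamics. We remove the monotonicity assumption in every dimension. We show that weak mixing is also equivalent to a uniform log-Sobolev inequality on tori, and to a finite-size condition. It is therefore stable under perturbation. It also implies analyticity of the pressure and a finitary coding with exponential tails. For the Potts model at any $\beta<\beta_c$, we obtain the optimal mixing time $O(N\log N)$ on cubes and tori with $N$ sites. The proof is a disagreement coupling built from a new block update, which splices in an independent replica.

## 1. Introduction

### 1.1 Setting

Distances are in the sup norm, and $B(x,k)$ is the closed ball. Fix a finite spin set $S$ and an integer $r\ge1$. An *interaction* is a translation-invariant family of factors $\varphi_e:S^e\to[0,\infty)$, indexed by the nonempty sets $e\subset\mathbb Z^d$ of diameter at most $r$.

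A *domain* $V$ is $\mathbb Z^d$, a torus $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ with $n>3r$, or a finite subset of $\mathbb Z^d$. In the last case we keep only the factors with $e\subset V$ (free boundary). Balls and complements are taken in $V$. For finite $\Lambda\subset V$ and $\tau\in S^V$, put
$$W_\Lambda(\sigma)=\prod_{e\cap\Lambda\ne\emptyset}\varphi_e(\sigma),\qquad \mu_\Lambda^\tau(\sigma)\propto W_\Lambda(\sigma)\,\mathbf 1\{\sigma=\tau\text{ off }\Lambda\}.$$
We assume throughout that the following holds for all finite $\Lambda$ in $V=\mathbb Z^d$.

**(H)** For every $\tau$, the set $\{\sigma:\sigma=\tau\text{ off }\Lambda,\ W_\Lambda(\sigma)>0\}$ is nonempty and connected under single-site changes.

This is automatic without hard constraints. It also holds for the hard-core and Widom–Rowlinson models, and for proper $q$-colourings with $q\ge2d+2$.

A configuration is *feasible* if all its factors are positive. By (H) we can *repair* any site, that is, change its spin so that all factors containing it become positive.

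For $\Delta\subset\Lambda$, let $m(\Delta,\Lambda)$ be the maximum over $\tau,\tau'$ of the total variation distance between the $\Delta$-marginals of $\mu_\Lambda^\tau$ and $\mu_\Lambda^{\tau'}$. *Weak mixing* means that there are $C,c>0$ with
$$m(\Delta,\Lambda)\le C|\Delta|e^{-c\operatorname{dist}(\Delta,\Lambda^c)}\quad\text{for all finite }\Delta\subset\Lambda\subset\mathbb Z^d.\tag{WM}$$
It implies that the Gibbs measure on $\mathbb Z^d$ is unique. *Strong mixing* requires decay in the distance from $\Delta$ to the set where $\tau\ne\tau'$.

*Glauber dynamics* resamples each site $x$ at rate one from $\mu^\sigma_{\{x\}}$. We start it from feasible configurations and write $H_t$ for its semigroup. For finite $V$, let $\mu_V$ be the Gibbs measure and $t_{\rm mix}(V)$ the worst-case total variation mixing time. A Gibbs measure $\mu$ satisfies the log-Sobolev inequality LSI($\alpha$) if, for all local $g$,
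$$\alpha\operatorname{Ent}_\mu(g^2)\le\mathcal E(g):=\sum_x\mu[\operatorname{Var}_xg].$$
Here $\operatorname{Ent}_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$. A subscript $x$ or $\Lambda$ on Var or Ent means that we condition on all other spins.

### 1.2 Previous results

Strong mixing implies a uniform LSI [SZ, MO]. In $d=2$, weak mixing implies strong mixing on squares [MOS]. In $d\ge3$ this route is blocked, because a boundary condition can induce a phase transition along the boundary; see [Sh] and the discussion in [MO]. To my knowledge, the best results without strong mixing in $d\ge3$ are the following.

* Martinelli and Olivieri [MO] proved that (WM) is equivalent to exponential ergodicity for *monotone* systems.
* Ott [O] deduced analyticity of the pressure for Ising and random-cluster models. He remarked that the input from [MO] "should hold for most lattice spin models with the weak mixing property".
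* Spinka [Sp] proved that (WM) gives a finitary coding with *power-law* tails, and obtained exponential tails under strong mixing. He allows more general hard constraints than (H).
* Yin and Khemani [YK] recently proved a constant *spectral gap* on tori for systems joined to a product measure by a path along which point-to-set correlations decay uniformly. This hypothesis is not directly comparable with (WM). It covers the Potts model for $\beta<\beta_c$, where the gap gives mixing in $O(N^2)$ single-site steps on $N$ sites.
* Blanca, Gheissari, Park and Zhang [BGPZ] proved the bound $N^{2+o(1)}$ for that model on cubes and tori. They stated that they expect $O(N\log N)$.

### 1.3 New results

**Theorem 1.** There are $K,\delta>0$, depending only on $d$, such that the following are equivalent for every interaction satisfying (H).

* **(a)** (WM) holds.
* **(b)** For some integer $\ell\ge r$ and all $\Delta\subset\Lambda\subset B(0,K\ell)$,
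$$\operatorname{dist}(\Delta,\Lambda^c)>\ell\ \text{ and }\ |\Delta|\le r|\Lambda|/\ell\quad\Longrightarrow\quad m(\Delta,\Lambda)\le\delta.\tag{1}$$
* **(c)** For some $\alpha>0$, $\mu_{\mathbb T_n}$ satisfies LSI($\alpha$) for all large $n$.
* **(d)** $t_{\rm mix}(\mathbb T_n)=O(\log n)$.
* **(e)** $\liminf_n t_{\rm mix}(\mathbb T_n)/n=0$.
* **(f)** There are $C,c>0$ and a Gibbs measure $\mu$ on $\mathbb Z^d$ such that, for all local $f$, feasible $\sigma$ and $t\ge0$,
$$|H_tf(\sigma)-\mu(f)|\le Ce^{-ct}\sum_x\|\nabla_xf\|_\infty .$$
Here $\|\nabla_xf\|_\infty$ is the largest change in $f$ caused by changing the spin at $x$.

In particular, the mixing time on tori is either $O(\log n)$ or $\Omega(n)$. Also, by (b), weak mixing with rate $o(k^{1-d})$ in place of $Ce^{-ck}$ already implies (WM).

**Theorem 2.** Assume (WM), let $\mu$ be the Gibbs measure, and fix $r'\ge r$.

1. $\mu$ satisfies LSI($\alpha$) for some $\alpha>0$.
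2. (WM) holds for $(\varphi_e\exp\psi_e)$ whenever $(\psi_e)$ is a sufficiently small real translation-invariant perturbation of range $r'$.
3. $\mu$ is a finitary factor of an i.i.d. process with exponential tails. That is, $\mu$ is the law of a translation-equivariant function $X$ of an i.i.d. field, and $X_0$ is determined by the field within a random radius that has an exponential tail.
4. There is $c>0$ such that, for all large $n$ and all $\psi:S^{B(0,r')}\to\mathbb C$ with $\|\psi\|_\infty<c$,
$$Z_n(\psi):=\mu_{\mathbb T_n}\Big[\exp\sum_x\psi(\sigma_{x+\cdot})\Big]\neq0 .$$
The pressure $\lim_n n^{-d}\log Z_n(\psi)$ is analytic on this set.

**Corollary 3.** Let $d,q\ge2$ and $0\le\beta<\beta_c(q,d)$. There is $\alpha>0$ such that the ferromagnetic $q$-state Potts model satisfies LSI($\alpha$) on every torus, and on every finite subset of $\mathbb Z^d$ with free boundary. On any such domain with $N\ge2$ sites, discrete-time Glauber dynamics mixes in $O(N\log N)$ steps.

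This confirms the expectation of [BGPZ]. The order $N\log N$ is optimal [HaS].

### 1.4 Method

Our construction resembles the disagreement coupling of Last and Otto [LO], which descends from [BM]. A single noise drives all boundary conditions, and the sampling rule is controlled by ratios of partition functions. The sampling is arranged so that disagreement spreads only through clusters of an independent process.

An ordinary block update cannot achieve this under (WM), since one disagreement on the boundary may influence the whole boundary layer of the block. We instead swap the block with an independent replica. This creates a seam along which the weights are wrong. Where the copies already agree, we correct the seam *before* the swap. Elsewhere we correct it *after* the swap. Each correction is a bulk operation, so weak mixing suffices, and only the second can spread disagreement.

Replica swaps appear in disagreement percolation in [B]. My use of them was also prompted by cut-and-reglue arguments for invertible quantum phases. Lemma 5 is the main new step. Other borrowed ideas are credited where they are used.

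## 2. A ratio estimate

Fix the constants
$$J=21^d,\quad K=40J,\quad\kappa=(42J+1)^d,\quad\varepsilon=\kappa^{-4},\quad\delta=\varepsilon/8 .$$
Given $\ell\ge r$, put
$$s=10\ell,\qquad L=Js,\qquad R=7JL,$$
so that $K\ell=4L$. Write $A^{+k}=\{x:\operatorname{dist}(x,A)\le k\}$ and $A^{-k}=\{x:B(x,k)\subset A\}$.

Call a domain *$\ell$-good* if (H) and (1) hold for all $\Delta\subset\Lambda$ contained in a ball of radius $4L$. Under (b), $\mathbb Z^d$ and all tori with $n\ge20L$ are $\ell$-good. In Sections 2–5, $V$ is an $\ell$-good domain.

The first lemma is a form of Alexander's ratio weak mixing [A].

**Lemma 4.** Suppose $\bar D=D^{+4\ell}$ lies in a ball of radius $4L$, and let $\Gamma=\bar D\setminus D$. For $a\in S^D$ and $b\in S^{\bar D^c}$, let $Z(a,b)=\sum_{\zeta\in S^\Gamma}W_\Gamma(a,\zeta,b)$. Then $Z>0$, and for all $a,a',b,b'$,
$$Z(a,b)Z(a',b')\ge(1-\delta)^2Z(a,b')Z(a',b).$$

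*Proof.* Positivity follows from (H). Consider the layers
$$M_k=\{x:k<\operatorname{dist}(x,D)\le k+r\},\qquad \ell\le k<2\ell.$$
They lie in $\Gamma$, at distance more than $\ell$ from $\Gamma^c$. Each site belongs to at most $r$ of them, so some $M=M_k$ has $|M|\le r|\Gamma|/\ell$.

Let $p_{ab}$ be the $M$-marginal of the Gibbs measure on $\Gamma$ with boundary condition $(a,b)$. By (1), any two of these marginals are within $\delta$ in total variation.

No factor meets both sides of $M$. Hence $Z(a,b)p_{ab}(\zeta)=u(a,\zeta)v(\zeta,b)$ for some functions $u,v$. It follows that, pointwise on $S^M$,
$$Z(a,b)Z(a',b')\,p_{ab}\,p_{a'b'}=Z(a,b')Z(a',b)\,p_{ab'}\,p_{a'b}.$$
Take square roots and sum over $S^M$. The result follows from
$$\sum\sqrt{p_{ab}p_{a'b'}}\le1,\qquad\sum\sqrt{p_{ab'}p_{a'b}}\ge\sum\min(p_{ab'},p_{a'b})\ge1-\delta.\qquad\square$$

## 3. The splice update

All random choices below are made by inverse transform sampling from independent uniform variables, called the *noise*. Thus two runs with the same noise make the same choice whenever they sample from the same distribution.

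For $z\in V$, put $A_z=B(z,2L)$ and $Q_z=B(z,3L)$.

**Lemma 5.** Let $z\in V$ and $U\subset V$, and write $A=A_z$, $Q=Q_z$. There is a random map $F:S^V\to S^V$ with the following properties.

1. $F$ changes only the spins in $Q$, and reads only the spins in $Q^{+r}$.
2. $F$ preserves $\mu_Q^\tau$ for every $\tau$.
3. There is an event of probability $\varepsilon$, called *failure*, which depends only on the noise. Off this event, for all $\sigma,\sigma'$,
$$\sigma=\sigma'\text{ on }U\cap Q\quad\Longrightarrow\quad F\sigma=F\sigma'\text{ on }Q\cap(U^{-s}\cup A^{-s}).$$

The construction depends on $U$ only through $U\cap Q$.

*Proof.* **The seam.** Let $\Sigma$ be the set of factor supports $e$ that meet both $A$ and $A^c$. Split it as
$$\Sigma_1=\{e\in\Sigma:e^{+5\ell}\subset U\},\qquad\Sigma_2=\Sigma\setminus\Sigma_1,$$
and put $\Sigma_0=\emptyset$. For $i=1,2$, let $D_i=\bigcup_{e\in\Sigma_i}e$ and $\bar D_i=D_i^{+4\ell}$. Then
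$$\bar D_i^{+r}\subset Q,\qquad\bar D_1^{+r}\subset U,\qquad\bar D_2\cap(U^{-s}\cup A^{-s})=\emptyset.\tag{2}$$
The first two claims follow from $r\le\ell$. For the third, each $e\in\Sigma_2$ contains a site outside $A$ and a site within $5\ell$ of $U^c$. So every site of $\bar D_2$ is within $5\ell$ of $A^c$ and within $10\ell$ of $U^c$.

**Three measures on pairs.** Fix a constant configuration $\tau_0$. Consider pairs $\xi=(\sigma,\eta)$ with $\sigma=\tau$ and $\eta=\tau_0$ off $Q$. Let $T$ be the involution that exchanges the two coordinates on $A$. Put $\bar\varphi_e(\xi)=\varphi_e(\sigma)\varphi_e(\eta)$. For $i=0,1,2$, define
$$\pi_i(\xi)\propto\prod_{e\in\Sigma_i}\bar\varphi_e(T\xi)\prod_{e\notin\Sigma_i,\ e\cap Q\ne\emptyset}\bar\varphi_e(\xi).$$
We check below that these weights are not identically zero. Clearly $\pi_0=\mu_Q^\tau\otimes\mu_Q^{\tau_0}$. Since $\bar\varphi_e\circ T=\bar\varphi_e$ for $e\notin\Sigma$,
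$$\pi_1(T\xi)=\pi_2(\xi).\tag{3}$$

**Comparing their marginals.** Fix $i\in\{1,2\}$. Write $a$ for the restriction of the pair $\xi$ to $D_i$, and $b$ for its restriction to $\bar D_i^c$. Every factor lies in $D_i$, lies in $\bar D_i^c$, or meets $\Gamma=\bar D_i\setminus D_i$. Only factors of the first kind differ between $\pi_0$ and $\pi_i$. So for $j\in\{0,i\}$ the marginal of $b$ has the form
$$\pi_j(b)\propto g(b)\sum_ah_j(a)\bar Z(a,b).$$
Here $h_j$ is the product of the factors inside $D_i$, and $g$ does not depend on $j$. The function $\bar Z>0$ is the product of the two replicas' partition functions on $\Gamma$.

By (H), there is a configuration on $D_i$ whose internal factors are all positive. Two copies of it form a pair fixed by $T$, so $h_j\not\equiv0$. The sum over $a$ is therefore positive for every $b$. Consequently $\pi_i$ is well defined. Moreover, the formula for the conditional law $\pi_j(\cdot\mid b)$ on $\bar D_i$ makes sense for every $b$, and it involves only the values of $b$ on $\bar D_i^{+r}$.

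Let $\theta=(1-\delta)^4$. Applying Lemma 4 to each replica gives
$$\bar Z(a,b)\bar Z(a',b')\ge\theta\,\bar Z(a,b')\bar Z(a',b).$$
Multiply by $h_0(a)h_i(a')g(b)g(b')$, sum over $a,a'$, and normalise. This gives $\pi_0(b)\pi_i(b')\ge\theta\,\pi_0(b')\pi_i(b)$. Summing over $b'$, or over $b$, yields
$$\theta\,\pi_i(b)\le\pi_0(b)\le\theta^{-1}\pi_i(b).\tag{4}$$

**An almost invariant map.** Define a random map $G$ as follows. Given $\sigma$:

* (i) Draw $\eta\sim\mu_Q^{\tau_0}$.
* (ii) Resample the pair $(\sigma,\eta)$ on $\bar D_1$ from the conditional law of $\pi_1$.
* (iii) Apply $T$.
* (iv) Resample the pair on $\bar D_2$ from the conditional law of $\pi_0$.
* (v) Output the first coordinate.

By (2), $G$ reads and changes only spins in $Q$.

Suppose $\sigma\sim\mu_Q^\tau$. After (i) the pair has law $\pi_0$. After (ii) its law is pointwise at most $\theta^{-1}\pi_1$, by (4). After (iii) it is at most $\theta^{-1}\pi_2$, by (3). After (iv) it is at most $\theta^{-2}\pi_0$, by (4) again. Since $\theta^2\ge1-\varepsilon$, the law $\mu_Q^\tau G$ of the output satisfies
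$$(1-\varepsilon)\,\mu_Q^\tau G\le\mu_Q^\tau .$$

**Exact invariance.** It follows that
$$\nu^\tau=\varepsilon^{-1}\big(\mu_Q^\tau-(1-\varepsilon)\mu_Q^\tau G\big)$$
is a probability measure. As a law on $S^Q$, it depends only on the values of $\tau$ on $Q^{+r}\setminus Q$.

To define $F\sigma$, declare failure with probability $\varepsilon$, independently of everything else. On failure, resample $Q$ from $\nu^\sigma$. Otherwise apply $G$. Properties 1 and 2 are immediate.

**Agreement.** Run $G$ with the same noise on $\sigma$ and $\sigma'$, where $\sigma=\sigma'$ on $U\cap Q$. Both runs draw the same $\eta$. Step (ii) reads only sites of $U\cap Q$, by (2), so it writes the same values in both runs. At this point the second coordinates agree everywhere, and the first coordinates agree on $U\cap Q$. After (iii), the first coordinates agree on $A\cup(U\cap Q)$. Step (iv) changes only $\bar D_2$, so property 3 follows from (2). $\square$

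## 4. A sweep that forgets its input

A *schedule* consists of a set $\mathcal N\subset V$ and a colouring $\chi:\mathcal N\to\{1,\dots,J\}$ such that:

* distinct points of $\mathcal N$ are at distance more than $L$;
* the balls $B(z,L)$, $z\in\mathcal N$, cover $V$;
* distinct points of the same colour are at distance more than $10L$.

By the first condition, a ball of radius $kL$ contains at most $(2k+1)^d$ points of $\mathcal N$, for each integer $k\ge1$. So a schedule can be obtained by taking a maximal separated set and colouring it greedily. A ball of radius $3R$ contains at most $\kappa$ points of $\mathcal N$.

Given a schedule, define
$$U_0=\emptyset,\qquad U_j=U_{j-1}^{-s}\cup\bigcup_{\chi(z)=j}A_z^{-s}.$$
Then $U_J\supset B(z,2L-Js)=B(z,L)$ for every $z\in\mathcal N$, so $U_J=V$.

*Layer $j$* applies the map of Lemma 5, with $U=U_{j-1}$, at every $z$ of colour $j$. Different points use independent noise. The updates in one layer read and write in the disjoint balls $B(z,4L)$, so they commute. The *sweep* $\Phi$ applies layers $1,\dots,J$ in order.

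**Lemma 6.** The sweep preserves every Gibbs measure on $V$. Moreover, for each $x\in V$:

* **(S1)** $(\Phi\sigma)_x$ depends only on the spins and the noise in $B(x,R)$.
* **(S2)** If no update centred in $B(x,R)$ fails, then $(\Phi\sigma)_x$ does not depend on $\sigma$.

*Proof.* Invariance follows from property 2, since a local function is affected by only finitely many updates. Each layer has range at most $7L$, which gives (S1).

For (S2), we prove the following by induction on $j$. If $x\in U_j$ and no update centred in $B(x,7jL)$ fails, then the spin at $x$ after $j$ layers does not depend on $\sigma$. This is vacuous for $j=0$.

If $x$ lies in no $Q_z$ of colour $j$, then $x\in U_{j-1}$ and layer $j$ leaves it unchanged. Otherwise $x\in Q_z\cap(U_{j-1}^{-s}\cup A_z^{-s})$ for some $z$ of colour $j$. All sites of $U_{j-1}\cap Q_z$ are within $6L$ of $x$. By induction, their spins before layer $j$ do not depend on $\sigma$. The update at $z$ does not fail, so property 3 completes the step. $\square$

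## 5. The log-Sobolev inequality

**Proposition 7.** For every finite $\ell$-good domain $V$, the measure $\mu_V$ satisfies LSI($\alpha$), where $\alpha>0$ depends only on $\ell$ and the interaction.

*Proof.* Write $\mu=\mu_V$, work on the set $\Omega$ of feasible configurations, and fix a schedule. Let $P_j$ be the Markov kernel of layer $j$, and let $P=P_1\cdots P_J$. Stars denote adjoints in $L^2(\mu)$.

If $p$ is the kernel of a single update on $Q$, then
$$p^*(\sigma,\eta)=p(\eta,\sigma)\,W_Q(\eta)/W_Q(\sigma).$$
This is again a Markov kernel that changes only $Q$ and reads only $Q^{+r}$. Hence $P^*=P_J^*\cdots P_1^*$ is realised by a random map satisfying (S1).

**Step 1: Lipschitz bounds.** Define a metric on $\Omega$ by
$$\rho(\sigma,\sigma')=\#\{z\in\mathcal N:\sigma_{B(z,L)}\ne\sigma'_{B(z,L)}\}.$$
Run either $P$ or $P^*$ from $\sigma$ and $\sigma'$ with common noise. By (S1), the outputs can differ on $B(z,L)$ only if $z$ is within $R+2L$ of a point counted by $\rho(\sigma,\sigma')$. There are at most $\kappa\rho(\sigma,\sigma')$ such $z$.

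For $P$, (S2) shows in addition that each such $z$ contributes with probability at most $\kappa\varepsilon$. Therefore, for all real $g$ and all $f>0$,
$$\operatorname{Lip}(Pg)\le\kappa^2\varepsilon\operatorname{Lip}(g),\qquad\operatorname{Lip}(\log P^*f)\le\kappa\operatorname{Lip}(\log f).\tag{5}$$

**Step 2: entropy contraction.** We claim that, for all $f>0$,
$$\operatorname{Ent}(P^*f)\le\tfrac12\operatorname{Ent}f.\tag{6}$$
The principle that bounds like (5) imply (6) is due to Caputo, Münch and Salez [CMS, CS]. Here is a direct proof.

For a positive probability density $f$, put
$$\Psi(f)=\operatorname{Ent}(P^*f)-\tfrac12\operatorname{Ent}f,\qquad g=\log P^*f,\qquad f'=\frac{e^{2Pg}}{\mu(e^{2Pg})}.$$
Since $\mu(e^g)=1$, the variational formula for entropy gives, for every density $h$,
$$\Psi(h)\ge\mu(h\,Pg)-\tfrac12\operatorname{Ent}h,$$
with equality at $h=f$. The right side is maximised at $h=f'$. Hence $\Psi(f')\ge\Psi(f)$.

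By (5), $\operatorname{Lip}(\log f')\le2\kappa^3\varepsilon\operatorname{Lip}(\log f)\le\frac12\operatorname{Lip}(\log f)$. So the iterates of $f\mapsto f'$ converge to the constant density $1$. Thus $\Psi(f)\le\Psi(1)=0$, and (6) follows by homogeneity.

**Step 3: comparison with single-site updates.** This step follows the "sweeping out" idea of [SZ]. Constants $C$ depend only on $\ell$ and the interaction.

Let $\operatorname{osc}_\Lambda g(\sigma)$ be the oscillation of $g$ over the feasible configurations that equal $\sigma$ off $\Lambda$. If $\Lambda$ lies in a ball of radius $4L$, then
$$\mu[\operatorname{Ent}_\Lambda g^2]+\mu[(\operatorname{osc}_\Lambda g)^2]\le C\sum_{y\in\Lambda}\mu[\operatorname{Var}_yg].\tag{7}$$
Indeed, given the spins off $\Lambda$, the dynamics in $\Lambda$ is a finite irreducible chain by (H). Up to translation, only finitely many such chains occur.

Let $f_0=f>0$ and $f_j=P_j^*f_{j-1}$. Let $\Pi_j$ be conditional expectation given the spins outside $\bigcup_{\chi(z)=j}Q_z$. Since $P_j\Pi_j=\Pi_j$, taking adjoints gives $\Pi_jf_j=\Pi_jf_{j-1}$. Given the outside spins, the blocks of colour $j$ are independent. Jensen's inequality, tensorisation of entropy and (7) now give
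$$\begin{aligned}\operatorname{Ent}f_{j-1}-\operatorname{Ent}f_j&\le\operatorname{Ent}f_{j-1}-\operatorname{Ent}(\Pi_jf_{j-1})\\&\le\sum_{\chi(z)=j}\mu[\operatorname{Ent}_{Q_z}f_{j-1}]\le C\,\mathcal E\big(\sqrt{f_{j-1}}\big).\end{aligned}\tag{8}$$

Next we show that
$$\mathcal E\big(\sqrt{f_j}\big)\le C\,\mathcal E\big(\sqrt{f_{j-1}}\big).\tag{9}$$
Put $g=\sqrt{f_{j-1}}$. If $x\in B(z,4L)$ for some $z$ of colour $j$, let $\Lambda_x=B(z,4L)$. Otherwise let $\Lambda_x=\{x\}$.

Suppose $\sigma,\sigma'\in\Omega$ differ only at $x$. Their images $\eta,\eta'$ under $P_j^*$, with common noise, agree off $\Lambda_x$. By the triangle inequality in $L^2$ of the noise,
$$\Big|\sqrt{f_j(\sigma)}-\sqrt{f_j(\sigma')}\Big|^2\le\mathbb E|g(\eta)-g(\eta')|^2\le P_j^*\big[(\operatorname{osc}_{\Lambda_x}g)^2\big](\sigma).$$
The right side therefore bounds $\operatorname{Var}_x\sqrt{f_j}$ at $\sigma$. Integrate against $\mu$, use the invariance of $\mu$ and (7), and sum over $x$. Each site lies in boundedly many $\Lambda_x$, so (9) follows.

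Combining (6), (8) and (9),
$$\operatorname{Ent}f\le2\sum_{j=1}^J(\operatorname{Ent}f_{j-1}-\operatorname{Ent}f_j)\le C\,\mathcal E(\sqrt f).$$
This extends to $f\ge0$ by continuity. Since $\mathcal E(|g|)\le\mathcal E(g)$, the proposition follows. $\square$

We recall how LSI($\alpha$) bounds mixing on $N$ sites. Let $P_{\rm Gl}$ resample one uniformly chosen site. Convexity and the standard inequality $\operatorname{Var}\sqrt f\le\operatorname{Ent}f$ give
$$\operatorname{Ent}(P_{\rm Gl}f)\le\operatorname{Ent}f-\frac1N\sum_x\mu[\operatorname{Ent}_xf]\le\Big(1-\frac\alpha N\Big)\operatorname{Ent}f.$$
Every feasible configuration has probability at least $e^{-CN}$. By Pinsker's inequality, the discrete chain mixes in $O(N\log N)$ steps. In continuous time we get
$$\|H_t(\sigma,\cdot)-\mu_V\|_{\rm TV}\le C\sqrt N\,e^{-\alpha t/2}.\tag{10}$$

## 6. Proof of Theorem 1

For (a)⇒(b), take $\ell$ large. Proposition 7 gives (b)⇒(c), inequality (10) gives (c)⇒(d), and (d)⇒(e) is trivial. It remains to prove (c)⇒(f), (f)⇒(a) and (e)⇒(b).

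**Finite speed of propagation.** Consider two Glauber evolutions whose initial states agree on $B(x,k)$. Suppose they use the same update rules, clocks and noise at all sites $y$ with $B(y,r)\subset B(x,k)$. With $v=e(2r+1)^d$, we have
$$\mathbb P(\text{they differ at }x\text{ at time }t)\le e^{1+vt-k/r}.\tag{11}$$
Indeed, a disagreement requires a time-ordered chain of $j=\lfloor k/r\rfloor$ clock rings ending at $x$, with steps of length at most $r$. The expected number of such chains is at most $((2r+1)^dt)^j/j!\le e^{vt-j}$.

**(c)⇒(f).** Combining an LSI with finite speed of propagation goes back to [HoS].

We may assume that $t$ is large. Let $n=\lceil e^{\alpha t/(2d)}\rceil$ and $k=\lceil r(v+1)t\rceil$. Tile $\mathbb Z^d$ by cubes of side $n$, with a uniformly random shift, and regard each cube as a torus.

Given a feasible $\sigma$, restrict it to each cube and repair the sites within distance $r$ of the cube's complement. This gives a feasible configuration on each torus. Let $Y^\sigma$ be the resulting family of independent torus dynamics. Let $X^\sigma$ be the dynamics on $\mathbb Z^d$ started from $\sigma$, with the same clocks and noise.

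A given site $x$ is within $k+2r$ of the complement of its cube with probability at most $Ct/n$. Hence, by (11),
$$\mathbb P\big(X_t^\sigma(x)\ne Y_t^\sigma(x)\big)\le Ct/n+e^{1-t}.$$

Let $\sigma'$ be another feasible configuration. By (10), we can couple $Y_t^\sigma$ and $Y_t^{\sigma'}$ so that on each torus they differ with probability at most $Ce^{-\alpha t/4}$. Glue these three couplings, conditionally on the shift. This couples $X_t^\sigma$ and $X_t^{\sigma'}$ so that they differ at each site with probability at most $Ce^{-ct}$. Therefore
$$|H_tf(\sigma)-H_tf(\sigma')|\le Ce^{-ct}\sum_x\|\nabla_xf\|_\infty .$$
A Gibbs measure exists by compactness and is invariant for $H_t$. Integrating $\sigma'$ against it gives (f).

**A comparison for the last two implications.** Let $\Delta\subset\Lambda\subset\mathbb Z^d$ be finite with $\operatorname{dist}(\Delta,\Lambda^c)>k$, and put $t=k/(2rv)$. Let $V$ be $\mathbb Z^d$, or a torus in which $\Lambda^{+r}$ embeds isometrically.

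Draw $\sigma\sim\mu_\Lambda^\tau$. Extend $\sigma_\Lambda$ to $V$ and repair the sites of $V\setminus\Lambda$ one at a time. The result $\tilde\sigma$ is feasible and equals $\sigma$ on $\Lambda$. The dynamics in $\Lambda$ with boundary condition $\tau$, started from $\sigma$, is stationary. So for every event $E$ depending only on $\Delta$, (11) gives
$$\big|\mu_\Lambda^\tau(E)-\mathbb E\,H_t\mathbf 1_E(\tilde\sigma)\big|\le|\Delta|\,e^{1-k/(2r)},\tag{12}$$
where $H_t$ is the semigroup on $V$.

**(f)⇒(a).** Take $V=\mathbb Z^d$ and $k=\operatorname{dist}(\Delta,\Lambda^c)-1$. Then (12) and (f) give $|\mu_\Lambda^\tau(E)-\mu(E)|\le C|\Delta|e^{-c'k}$, uniformly in $\tau$ and $E$.

**(e)⇒(b).** Take $V=\mathbb T_n$ and $k=\ell=\lfloor n/(5K)\rfloor$. For all $\Delta,\Lambda$ as in (b), inequality (12) gives
$$\big|\mu_\Lambda^\tau(E)-\mu_{\mathbb T_n}(E)\big|\le n^de^{1-\ell/(2r)}+2^{-\lfloor t/t_{\rm mix}(\mathbb T_n)\rfloor}.$$
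Since $t$ is of order $n$, the right side tends to zero along the subsequence provided by (e). So (b) holds for some $\ell$. $\square$

## 7. Proof of Theorem 2

Under (WM), condition (b) holds for every sufficiently large $\ell$.

**Part 1.** By uniqueness of the Gibbs measure, $\mu_{\mathbb T_n}\to\mu$ locally. Pass to the limit in (c).

**Part 2.** Regard the interaction as having range $r'$, by adding factors equal to $1$. Choose $\ell$ so that (b) holds with $\delta/2$ in place of $\delta$. The perturbation does not affect (H). Condition (b) involves finitely many quantities $m(\Delta,\Lambda)$, each continuous in $\psi$. So (b) persists for small $\psi$, and Theorem 1 gives (WM).

**Part 3.** We use coupling from the past [PW], as in [BS, Sp].

First fix a schedule, on $\mathbb Z^d$ or on a large torus, and let $\Phi_1,\Phi_2,\dots$ be independent sweeps. Suppose that $(\Phi_1\circ\dots\circ\Phi_t\,\sigma)_x$ depends on $\sigma$. Tracing a disagreement backwards with (S1) and (S2) produces points $z_1,\dots,z_t\in\mathcal N$ such that:

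* $z_1\in B(x,R)$ and $\operatorname{dist}(z_i,z_{i+1})\le3R$;
* the update at $z_i$ fails in $\Phi_i$.

The expected number of such *failure chains* is at most $(\kappa\varepsilon)^t$. Hence
$$X=\lim_{t\to\infty}\Phi_1\circ\dots\circ\Phi_t\,\sigma$$
exists almost surely and does not depend on $\sigma$. Drawing $\sigma$ from the Gibbs measure shows that $X$ has the Gibbs law.

To make this equivariant on $\mathbb Z^d$, we choose the schedule at random. Give the sites i.i.d. uniform labels, and define recursively:

* $x\in\mathcal N$ if and only if no site of $B(x,L)$ with a smaller label is in $\mathcal N$;
* $\chi(z)$ is the least colour not used by points of $\mathcal N\cap B(z,10L)$ with smaller labels.

These recursions follow paths with decreasing labels and steps of length at most $10L$. The probability that such a path of $t$ steps starts at a given site is at most $(20L+1)^{dt}/t!$. So the schedule is almost surely well defined.

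Also give each site an independent sequence of noises, one for each sweep, and implement Lemma 5 in a translation-covariant way. Then $X$ is an equivariant function of an i.i.d. field. Its law is $\mu$, because this is true conditionally on the schedule.

The update rule at $z$ depends only on the schedule in $B(z,6L)$. So the i.i.d. field in $B(0,5Rt)$ determines $X_0$, unless one of the following occurs:

* there is a failure chain of length $t$ for $x=0$;
* a decreasing path of $t$ steps starts in $B(0,4Rt)$.

The total probability is at most
$$(\kappa\varepsilon)^t+(8Rt+1)^d(20L+1)^{dt}/t!\le Ce^{-t}.$$

**Part 4.** As in [O], we turn the perfect sampler into a polymer expansion.

Choose $\ell$ with $L\ge r'$. Fix a schedule on $\mathbb T_n$, $n\ge20L$, and let $X\sim\mu_{\mathbb T_n}$ be constructed as above. Assign each site to a point of $\mathcal N$ within distance $L$, and put
$$1+g_z(\sigma)=\exp\sum_{x\text{ assigned to }z}\psi(\sigma_{x+\cdot}).$$
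Then $g_z$ depends only on the spins in $B(z,2L)$. If $c$ is small, independently of $n$, then $|g_z|\le\varepsilon$.

Consider the vertex set $\mathcal N\times\{0,1,2,\dots\}$. For $t\ge1$, the vertex $(z,t)$ carries the noise of the update at $z$ in $\Phi_t$. The *children* of $(z,t)$ are the vertices $(z',t+1)$ with $\operatorname{dist}(z,z')\le3R$.

Identify each $I\subset\mathcal N$ with $I\times\{0\}$. Let $Y(I)$ be the set of failed vertices that can be reached from $I$ by repeatedly passing to a failed child. It is almost surely finite. For a finite vertex set $\gamma=I\cup Y$, where $I$ is its part at level $0$, define
$$w(\gamma)=\mathbb E\Big[\mathbf 1\{Y(I)=Y\}\prod_{z\in I}g_z(X)\Big].$$
Then $Z_n(\psi)=\sum_\gamma w(\gamma)$, and the sum converges absolutely. Also $|w(\gamma)|\le\varepsilon^{|\gamma|}$, and $w(\gamma)=0$ if $\gamma$ is nonempty and misses level $0$.

The variable inside the expectation depends only on the noise at the children of $\gamma$. This is clear for the indicator. For the product, work on the event $Y(I)=Y$, and let $X^{(t)}=\lim_u\Phi_{t+1}\circ\dots\circ\Phi_u\,\sigma$. We show by downward induction on $t$ that, for each $(z,t)\in\gamma$, this noise determines $X^{(t)}$ on $B(z,2R)$.

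Take $x\in B(z,2R)$. By Lemma 6, $X^{(t)}_x$ is determined by the noise at the children of $(z,t)$, unless some $(z',t+1)$ with $z'\in B(x,R)$ fails. In that case we also need $X^{(t+1)}$ on $B(x,R)\subset B(z',2R)$. But then $(z',t+1)\in Y$, so the induction hypothesis applies.

Call two vertices *linked* if their levels differ by at most $1$ and their positions by at most $6R$. Each vertex is linked to at most $\kappa_1=3(84J+1)^d$ vertices, including itself.

Let $\gamma_i=I_i\cup Y_i$ be the linked components of $\gamma$. Their sets of children are disjoint, and $\{Y(I)=Y\}=\bigcap_i\{Y(I_i)=Y_i\}$. Hence $w(\gamma)=\prod_iw(\gamma_i)$. So $Z_n(\psi)$ is a polymer partition function. The polymers are the finite connected vertex sets, and two polymers are incompatible if they contain linked vertices.

We use the Kotecký–Preiss theorem ([KP]; see also [FV, Ch. 5]). It states that if a finite polymer system satisfies
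$$\sum_{\gamma'\text{ incompatible with }\gamma}|w(\gamma')|e^{|\gamma'|}\le|\gamma|\quad\text{for all polymers }\gamma,$$
then its partition function $Z$ is nonzero, and $|\log Z|\le\sum_\gamma|w(\gamma)|e^{|\gamma|}$, where the sum is over polymers.

At most $(e\kappa_1)^k$ polymers of size $k$ contain a given vertex. Our constants satisfy $2e^2\kappa_1^2\varepsilon\le1$. So the sum of $|w(\gamma)|e^{|\gamma|}$ over polymers containing a given vertex is at most
$$\sum_{k\ge1}(e^2\kappa_1\varepsilon)^k\le1/\kappa_1.$$
The criterion therefore holds. Apply it to the polymers below a given level, and let that level tend to infinity. Every polymer of nonzero weight meets level $0$, so
$$e^{-|\mathcal N|}\le|Z_n(\psi)|\le e^{|\mathcal N|}.$$

Thus the functions $n^{-d}\log Z_n(\psi)$, normalised to vanish at $\psi=0$, are analytic and have uniformly bounded real parts. They form a normal family. For real $\psi$ they converge, by the usual existence of the pressure. Vitali's theorem gives an analytic limit on $\{\|\psi\|_\infty<c\}$. $\square$

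## 8. Proof of Corollary 3

We use the sharpness theorem of Duminil-Copin, Raoufi and Tassion [DRT, Theorem 1.2]. For $\beta<\beta_c$ there is $c>0$ with the following property. Under the wired random-cluster measure on a graph-distance ball of radius $\ell$ in $\mathbb Z^d$, the centre is connected to the boundary with probability at most $e^{-c\ell}$.

Let $V$ be $\mathbb Z^d$ or a finite subset of it. Let $\Delta\subset\Lambda\subset V$ be finite, with $\operatorname{dist}(\Delta,V\setminus\Lambda)>\ell$. We bound $m(\Delta,\Lambda)$ by the standard exploration coupling.

Let $\phi$ be the random-cluster measure on the edges of $V$ that meet $\Lambda$, with $V\setminus\Lambda$ wired. In the Edwards–Sokal coupling for $\mu_\Lambda^\tau$, the edges have law $\phi^\tau$. This is $\phi$ conditioned on the decreasing event that no open path joins boundary sites of different colours.

Reveal the open cluster of $V\setminus\Lambda$ in a sample of $\phi$, one edge at a time. Reveal the same edges in a sample of $\phi^\tau$. By the FKG property, the second sample can be kept below the first. When the exploration stops, all edges leaving the cluster are closed in both samples. The unexplored part then has the same free law in both, and we give it the same edges and colours.

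This couples $\mu_\Lambda^\tau$ with the measure for a constant boundary condition so that the spins agree off that cluster. By comparison of boundary conditions and [DRT],
$$m(\Delta,\Lambda)\le2\,\phi(\Delta\leftrightarrow V\setminus\Lambda)\le2|\Delta|e^{-c\ell}.$$
The bound is uniform in $V$, because deleting edges only decreases the random-cluster measure.

Hence, for one sufficiently large $\ell$, all these domains are $\ell$-good. So are all tori with $n\ge20L$. Proposition 7 gives a uniform LSI, and the finitely many smaller tori affect only the constant. The mixing bound follows as at the end of Section 5. $\square$
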